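\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[From vortices to singular strings]
{From Abelian Higgs vortices to singular Nambu--Goto strings through polygonal approximation, with application to motionless knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vortex lines of the Abelian Higgs model are known to follow a Nambu--Goto string, for suitable data, while its world sheet remains smooth. We go past the singularities. Every closed string in $\R^3$ whose kinks and cusps are in general position is a limit of solutions of the field equations up to its first self-intersection, and for all time if it has none. This holds for every value of the coupling constant, for the Ginzburg--Landau wave equation, and also for ``wiggly'' strings. In particular, a vortex knot of any shape can stand still in the limit. The main step is a weak-strong uniqueness principle for polygonal strings, obtained from a relative energy on null hyperplanes.
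\end{abstract}
\maketitle

\section*{Introduction}

Several relativistic field theories have solutions whose energy concentrates along moving curves. The standard example is the Abelian Higgs model, for a complex function $\phi$ and a real $1$-form $A$ on Minkowski space $\R^{1+3}$, with metric $\eta={\rm diag}(-1,1,1,1)$. Its Lagrangian is
\begin{equation}\label{AH}
\mathcal L=\frac12\langle D^\alpha\phi,D_\alpha\phi\rangle+\frac{\e^2}{4}F^{\alpha\beta}F_{\alpha\beta}+\frac{\lambda}{8\e^2}(1-|\phi|^2)^2,
\end{equation}
where $D=d-iA$, $F=dA$, $\langle\cdot,\cdot\rangle$ is the real scalar product of $\mathbb C$, and $\lambda>0$ is fixed. Since the work of Nielsen and Olesen \cite{NO}, vortex lines have been expected to move, as $\e\to0$, like Nambu--Goto strings. Much of the theory of cosmic strings rests on this approximation \cite{VS}.

The approximation was justified, for suitable data, by Jerrard \cite{Je} for the equation without gauge field and by Czubak and Jerrard \cite{CJ} for \eqref{AH} and a range of $\lambda$. (See \cite{GJ} for the different regime of nearly parallel filaments.) These theorems stop when the world sheet ceases to be smooth. This is a serious restriction: an open set of smooth loops develop \emph{cusps} during every oscillation \cite{JNO}, and loops formed by reconnection carry corners, or \emph{kinks}, from the start. Beyond singularities there is a convergence theorem of Bellettini, Novaga and Orlandi \cite{BNO}, conditional on several hypotheses on the limit. The effect of kinks and cusps on the fields has mostly been studied numerically \cite{MPSV,HLUU}, and in \cite{Je} results that are global in time are expected to fail in general.

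In this paper we show that generic kinks and cusps are no obstruction to realizing a string as a limit of fields. To a solution of \eqref{AH} we attach its energy-momentum tensor
$$
T_\e^{\alpha\beta}=\langle D^\alpha\phi,D^\beta\phi\rangle+\e^2F^{\alpha\gamma}F^\beta{}_\gamma-\eta^{\alpha\beta}\mathcal L
$$
and its vorticity, written as a closed $2$-form or, with $\epsilon^{0123}=1$, as a bivector:
$$
\omega=d\langle i\phi,D\phi\rangle+F,\qquad
J_\e^{\alpha\beta}=\frac1{4\pi}\epsilon^{\alpha\beta\gamma\delta}\omega_{\gamma\delta}.
$$
The tension $\mu>0$ is the infimum of the planar energy $\int_{\R^2}e_\e$, where
\begin{equation}\label{planar}
e_\e=\frac12|D_1\phi|^2+\frac12|D_2\phi|^2+\frac{\e^2}2F_{12}^2+\frac\lambda{8\e^2}(1-|\phi|^2)^2,
\end{equation}
over smooth pairs equal to $(e^{i\theta},d\theta)$ outside a compact set. It does not depend on $\e$. The limit objects are the following.

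\begin{definition}\label{def}
A string is a map
$$
X(u,v)=\Big(u+v,\;x_0+\int_0^ua+\int_0^vb\Big)\in\R^{1+3},\qquad (u,v)\in\R^2/\mathbb Z(L,-L),
$$
where $a,b$ are measurable, $L$-periodic, have the same mean and take values in the closed unit ball of $\R^3$. It is a Nambu--Goto string if $|a|=|b|=1$, and a wiggly string otherwise. We call it:

\smallskip\noindent
i) embedded on an open interval $I\ni0$, if it is injective on $\{u+v\in I\}$;

\smallskip\noindent
ii) polygonal, if $a$ and $b$ are step functions of unit length with no common value;

\smallskip\noindent
iii) tame, if $a$ and $b$ are piecewise continuous and, whenever the segments $[a(u-),a(u+)]$ and $[b(v-),b(v+)]$ meet, $a$ and $b$ are $C^1$ and of unit length near $u$ and $v$ respectively, with $|a'(u)|\ne|b'(v)|$.
\end{definition}

Kinks are the jumps of $a$ and $b$, and cusps are the points where $a(u)=b(v)$. For a Nambu--Goto string with $a,b$ piecewise $C^1$, tameness is a general position condition. The chords spanning the jumps of one curve must miss the other curve and its chords, and the two speeds must differ at each cusp. With $\ell=\partial_uX=(1,a)$ and $k=\partial_vX=(1,b)$, we define the measures
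\begin{equation}\label{TX}
T_X=\mu\,X_\#\big[(\ell\otimes k+k\otimes\ell)\,du\,dv\big],\qquad
J_X=X_\#\big[(\ell\otimes k-k\otimes\ell)\,du\,dv\big].
\end{equation}
Throughout, a solution means a global smooth solution of finite energy.

\begin{theorem}\label{main}
Let $\lambda>0$ and let $X$ be a tame string, embedded on $I$ (possibly $I=\R$). There are solutions of \eqref{AH} whose energy tends to $2\mu L$ and such that, as $\e\to0$,
\begin{equation}\label{conv}
T_\e\to T_X,\qquad J_\e\to J_X\qquad\text{in the sense of distributions on }I\times\R^3.
\end{equation}
\end{theorem}

The energy density is equicontinuous in time for the weak topology, and $T_X^{00}$ has mass $2\mu L$ at each time. Hence the energy outside any neighborhood of the world sheet tends to zero, locally uniformly in $t\in I$. For these solutions, no energy is lost at kinks and cusps in the limit.

For polygonal strings we can say more. We call a family of data \emph{well prepared} for $X$ if its energy tends to $2\mu L$ and, at $t=0$, for every test function $\psi$,
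\begin{equation}\label{prepared}
\int\psi\,T_\e^{\alpha0}dx\to\mu\int_0^L\psi(X)(\ell+k)^\alpha dv,\qquad
\int\psi\,J_\e^{\alpha0}dx\to\int_0^L\psi(X)(\ell-k)^\alpha dv,
\end{equation}
the integrands on the right being evaluated at $(-v,v)$.

\begin{theorem}\label{poly}
Let $\lambda>0$ and let $X$ be a polygonal string, embedded on $I$. Then well prepared data exist, and \eqref{conv} holds for every family of solutions with well prepared data.
\end{theorem}

\begin{theorem}\label{GL}
Both theorems hold for the Ginzburg--Landau wave equation, obtained by setting $A=0$ in \eqref{AH}, with $\mu=\pi$ and with $T_\e$ and the energy divided by $|\log\e|$.
\end{theorem}

Theorem \ref{main}, like the two main theorems of \cite{Je}, is an existence statement. We do not prove that all well prepared data follow a curved string past a cusp or a kink, and we give no rate. Self-intersections are excluded, since vortices are expected to reconnect there.

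Section \ref{examples} gives three examples. In Section \ref{analysis} we prove the convergence in Theorem \ref{poly} by a relative energy argument \cite{Da}. We use it in Eulerian form, with a relative energy that is homogeneous of degree one and so makes sense for measures, as in \cite{BD}. Its positivity comes from a lower bound on two-dimensional slices, as in \cite{Je,CJ}. Here the slices lie in null hyperplanes, so that the test vector is constant across a kink and no derivative of the string appears. We then approximate tame strings by embedded polygonal ones. The two appendices contain the construction of the data and the proof of Theorem \ref{GL}.

\section{Examples of singular strings}\label{examples}

For $r>0$ we write $a_r(u)=\frac1r\int_u^{u+r}a$, and likewise for $b$. Two distinct parameters with the same time can be written $(u+r,v)$ and $(u,v+r)$ with $0<r\le L/2$, and
\begin{equation}\label{self}
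X(u+r,v)=X(u,v+r)\iff a_r(u)=b_r(v).
\end{equation}

\subsection{A loop with kinks}
Let $a=\pm(0,0,1)$, each value being taken on half a period, and let $b$ be the unit tangent of a horizontal triangle of perimeter $L$. Then $a_r$ is vertical, while $b_r$ is horizontal and nonzero. So this polygonal string is embedded on $\R$. By Theorem \ref{poly}, all well prepared solutions follow it through every collision of its kinks.

\subsection{A loop with cusps}
Take $L=2\pi$ and
$$
a(u)=(\cos u,\sin u,0),\qquad b(v)=(\cos2v,0,\sin2v),
$$
which is one of Burden's loops \cite{Bu}. It has cusps where $a=b=\pm(1,0,0)$, and it is tame because $|a'|=1$ and $|b'|=2$. It is embedded on $\R$ because $r|a_r|=2\sin(r/2)>\sin r=r|b_r|$ for $0<r\le\pi$. Theorem \ref{main} applies for all time.

\subsection{Wiggly strings and motionless knots}
Where the world sheet is timelike, the density of $T_X$ with respect to area is an endomorphism of the tangent plane with determinant $\mu^2$. This is the equation of state of Carter and Vilenkin \cite{Ca,Vi}: energy density times tension equals $\mu^2$. It is known that wiggly strings are limits of oscillating Nambu--Goto strings \cite{Ne,Br,BHNO}, and \cite{Je} obtains wiggly travelling waves as limits of fields. Theorem \ref{main} obtains in this way every tame embedded closed wiggly string.

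In particular, let $\gamma$ be any embedded closed $C^1$ curve, parametrized by arclength. The string $X=(u+v,\gamma(v))$, for which $a=0$ and $b=\gamma'$, is tame and embedded on $\R$. So there are solutions whose energy and vorticity concentrate on the \emph{fixed} curve $\gamma$ for all time, with unit vorticity and energy $2\mu$ per unit length.

\section{Analysis of the singular limit}\label{analysis}

\subsection{A lower bound on null slices}\label{slices}

The tensors $T_\e$ and $J_\e$ are divergence free, and $|T_\e|+|J_\e|\le CT_\e^{00}$. For $J_\e$ this bound follows from
$$
\omega_{\alpha\beta}=2\langle iD_\alpha\phi,D_\beta\phi\rangle+(1-|\phi|^2)F_{\alpha\beta}.
$$
We call a covector $\xi$ causal if $\xi_0\ge|(\xi_1,\xi_2,\xi_3)|$. The dominant energy condition states that $T_\e(\xi,\xi')\ge0$ for causal $\xi,\xi'$.

Consider solutions with bounded energy. Along a subsequence, $T_\e1_{t>0}$ and $J_\e1_{t>0}$ converge to measures $T$ and $J$, and
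\begin{equation}\label{DEC}
|T|+|J|\le CT^{00},\qquad T(\xi,\xi')\ge0\quad\text{for causal }\xi,\xi'.
\end{equation}

Fix a unit vector $b\in\R^3$. Let $y\in\R^2$ denote orthonormal coordinates on $b^\perp$, and set
$$
k=(1,b),\qquad q=t-b\cdot x,\qquad \xi=dq .
$$
A \emph{clock} for $k$ is a smooth function $s$ on $\R^{1+3}$ such that $ds$ is timelike and $ds(k)=1$. An example is $s=t$. For any clock, $(s,q,y)$ are global coordinates in which $k=\partial_s$. Since $\eta^{-1}(ds,\xi)=-1$, we can write
\begin{equation}\label{split}
ds=\zeta+\kappa\xi,\qquad \kappa=-\tfrac12\eta^{-1}(ds,ds)>0,
\end{equation}
where $\zeta$ is null and causal and $\eta^{-1}(\zeta,\xi)=-1$.

A \emph{slice} is a surface on which $s$ and $q$ are constant. It may be curved, but it lies in a null hyperplane, so its induced metric is exactly $|dy|^2$. In every Lorentz frame,
$$
\tfrac12(T_\e^{00}-T_\e^{33})=e_\e+\tfrac12\e^2F_{03}^2,\qquad 2\pi J_\e^{03}=\pm\omega_{12}.
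$$
Choose a frame whose axes $1,2$ are tangent to the slice. Then $\xi$ and $\zeta$ are multiples of $dx^0\mp dx^3$, with factors whose product is $1/2$. Therefore
\begin{equation}\label{point}
T_\e(\xi,\zeta)\ge e_\e,\qquad 2\pi J_\e(\xi,ds)=\pm\omega_{12},
\end{equation}
where $e_\e$ and $\omega_{12}$ now refer to the restriction of $(\phi,A)$ to the slice, in the coordinates $y$. We denote by $\mathsf p$ the projection $(s,q,y)\mapsto(s,q)$.

\begin{lemma}\label{lower}
Let $Q$ be an open rectangle in the $(s,q)$ plane and $\Delta'\Subset\Delta$ concentric discs, with $Q\times\Delta\Subset\{t>0\}$. Assume that $T=0$ on $Q\times(\Delta\setminus\overline{\Delta'})$ and that
$\mathsf p_\#[1_{Q\times\Delta}J(\xi,ds)]=\pm ds\,dq$ on $Q$. Then
$$
\mathsf p_\#[1_{Q\times\Delta}T(\xi,\zeta)]\ge\mu\,ds\,dq\quad\text{on }Q.
$$
\end{lemma}

\begin{proof}
Let $N\subset\Delta\setminus\overline{\Delta'}$ be a closed concentric annulus. Let $\chi(y)$ be a cutoff equal to $1$ on the disc surrounded by $N$ and to $0$ beyond $N$. Put $n_\e(s,q)=\frac1{2\pi}\int\chi\,\omega_{12}\,dy$. Since $d\omega=0$,
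$$
|\nabla n_\e|\le C\int_NT_\e^{00}\,dy\longrightarrow0\quad\text{in }L^1_{\rm loc}(Q).
$$
As $n_\e\to\pm1$ weakly, Poincar\'e's inequality gives convergence in $L^1_{\rm loc}(Q)$. Along a subsequence, for almost every $(s,q)$, we thus have $n_\e\to\pm1$ and $\int_Ne_\e\,dy\to0$.

Fix such a slice, and choose a concentric circle in $N$, of radius $R=R_\e$, on which $\oint e_\e\to0$. On this circle $\varrho=|\phi|\to1$ in $H^1$, hence uniformly. Write $\phi=\varrho e^{i\vartheta}$ there. The integral of $\omega$ over the enclosed disc is
$$
2\pi\deg\phi+\oint(\varrho^2-1)(d\vartheta-A)=2\pi\deg\phi+o(1).
$$
It also equals $2\pi n_\e+o(1)$, since $|\omega_{12}|\le Ce_\e$. So the degree is $\pm1$ for small $\e$.

Regard $\varrho$, $\vartheta$ and the tangential part $A_\tau$ of $A$ as depending on the angle only. With $w=(1-(|y|-R)/\e)_+$, redefine the fields for $|y|>R$ as
$$
\big(1+w(\varrho-1)\big)e^{i\vartheta},\qquad d\vartheta+w(A_\tau-d\vartheta).
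$$
The energy in $\{|y|>R\}$ is now at most $C\e\oint e_\e$. The scalar field and the tangential part of the connection are continuous across the circle. After a change of gauge, a mollification and possibly a complex conjugation, we get a competitor in the definition of $\mu$. Hence $\liminf\int_{|y|<R}e_\e\ge\mu$. We conclude by \eqref{point} and Fatou's lemma.
\end{proof}

\subsection{Relative energy for a polygonal string}

Let $X$ be polygonal and embedded on $I$, and let the data be well prepared. We work in $M=\{t<\sup I\}$. Let $\Sigma$ be the part of the world sheet in $M\cap\{t\ge0\}$, and let $T_*,J_*$ be the restrictions of $T_X,J_X$ to $\{t\ge0\}$. The jumps of $a$ and $b$ cut the sheet into closed timelike parallelograms, which we call \emph{faces}. Their corners are the \emph{vertices}, where two kinks collide. A bounded time interval contains finitely many vertices.

Since $\partial_v\ell=\partial_uk=0$, an integration by parts shows that the divergences of $T_*$ and $J_*$ are the measures on $\{t=0\}$ appearing on the right of \eqref{prepared}. So
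$$
S=T-T_*,\qquad G=J-J_*
$$
are divergence free in $M$. Let $K\subset\{t\ge0\}$ be the union of their supports. We want to prove that $K$ is empty.

On a face where $\partial_vX=k$, we have $\xi(k)=0$, $\zeta(k)=1$ and $\xi(\ell)=1-a\cdot b>0$. Such a face is transverse to the slices, and $ds\,dq=\xi(\ell)\,du\,dv$ on it. On this face, therefore,
\begin{equation}\label{face}
T_*(\xi,\xi)=0,\qquad T_*(\xi,\zeta)=\mu\,ds\,dq,\qquad J_*(\xi,ds)=ds\,dq .
\end{equation}
Thus the string achieves equality in Lemma \ref{lower}, whatever the value of $a$. Our relative energy is $S(\xi,ds)$.

\begin{lemma}\label{core}
Let $s$ be a clock for $k$, with $\Omega=\{s<s_1\}\subset M$. Let $K_0$ be a bounded, relatively open and closed subset of $K\cap\Omega$. Assume that:

\smallskip\noindent
i) $\Sigma\cap K_0\subset\Pi$, where $\Pi$ is empty, or one face, or two faces sharing an edge parallel to $k$, and $\partial_vX=k$ on $\Pi$;

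\smallskip\noindent
ii) almost every slice meeting $\Sigma\cap K_0$ contains an open disc $\Delta\Subset\{t>0\}$ with the following properties. The slice meets $K_0$ only in $\Delta$, the closed disc $\overline\Delta$ misses $K\setminus K_0$, and $\overline\Delta\cap\Sigma$ is a single point, interior to $\Delta$ and to a face of $\Pi$.

\smallskip\noindent
Then $K_0$ is empty.
\end{lemma}

\begin{proof}
The restrictions $S_0,G_0$ of $S,G$ to $K_0$ are divergence free in $\Omega$.

\emph{Step 1: conservation.} Let $\psi(s,q)$ be smooth and vanish for $s$ near $s_1$. Since $K_0$ is bounded, $\int_s^{s_1}\psi(\sigma,q)\,d\sigma$ is an admissible test function. As $G_0(\xi,\xi)=0$, it gives $\int\psi\,G_0(\xi,ds)=0$, that is,
\begin{equation}\label{flux}
\mathsf p_\#G_0(\xi,ds)=0 .
\end{equation}
If $\psi$ depends on $s$ only, the same test function and \eqref{split} give
\begin{equation}\label{energy}
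\int\psi(s)\,S_0(\xi,\zeta)+\int\psi(s)\,\kappa\,S_0(\xi,\xi)=0 .
\end{equation}

\emph{Step 2: positivity.} We claim that $m=\mathsf p_\#S_0(\xi,\zeta)\ge0$. By \eqref{DEC}, \eqref{face} and i), the negative part of $m$ is absolutely continuous and carried by $\mathsf p(\Sigma\cap K_0)$. So it suffices to prove $m\ge0$ near each point $(s,q)$ whose slice is as in ii).

By compactness, the properties in ii) persist, with the same $\Delta$, on a small rectangle $Q$ around $(s,q)$. Moreover, $K\cup\Sigma$ meets $Q\times\Delta$ only inside $Q\times\Delta'$, for some $\Delta'\Subset\Delta$. So $T=0$ on $Q\times(\Delta\setminus\overline{\Delta'})$. The flux condition of Lemma \ref{lower} follows from \eqref{face} and \eqref{flux}. That lemma and \eqref{face} give $m\ge0$ on $Q$, as claimed.

By \eqref{face} we also have $S_0(\xi,\xi)=1_{K_0}T(\xi,\xi)\ge0$. So \eqref{energy} implies
\begin{equation}\label{null}
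T(\xi,\xi)=0\quad\text{on }K_0 .
\end{equation}

\emph{Step 3: rigidity.} We use two facts about a divergence free vector measure.

(a) If it is parallel to $k$, it is independent of $s$. If in addition it has bounded support and is defined on an open union of half-lines $\{s<s_1,\ (q,y)\text{ fixed}\}$, it vanishes.

(b) If it is locally supported in a plane, it is tangent to that plane. (Test with the product of a cutoff and an affine function vanishing on the plane.)

By \eqref{DEC}, the density of $T$ maps causal covectors to future causal vectors. A causal vector annihilated by $\xi$ is parallel to $k$. So \eqref{null} shows that the vector measure $T\xi$ is parallel to $k$ on $K_0$. The same is true of $T_*\xi$, and (a) gives
$$
S_0\xi=0 .
$$
On the part of $K_0$ outside the interiors of the faces of $\Pi$, we have $S_0=T$, hence $T\xi=0$. There $\xi(T\xi')=0$, so $T\xi'$ is parallel to $k$, for every causal $\xi'$. By symmetry, $S_0$ is a multiple of $k\otimes k$ on this part.

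By (a), $S_0$ vanishes outside $\Pi+\R k$. Near an interior point of a face of $\Pi$ this set is a plane, because $q$ increases strictly with $u$ on $\Pi$. By (b), $S_0$ is there a combination of $\ell\otimes\ell$, $\ell\otimes k+k\otimes\ell$ and $k\otimes k$. Since $S_0\xi=0$ and $\xi(\ell)\neq0$, only the last term is present. Thus $S_0$ is a multiple of $k\otimes k$ everywhere, and $S_0=0$ by (a).

Now \eqref{DEC} gives $|G_0|\le CT_*^{00}$. So $G_0$ is carried by the interiors of the faces of $\Pi$, where it is a multiple of $\ell\otimes k-k\otimes\ell$ by (b). Then $G_0\xi$ is parallel to $k$ and vanishes by (a). This forces $G_0=0$. As $K_0$ is open in $K$, it is empty.
\end{proof}

The lemma also holds with $u$ and $v$ exchanged. Only the sign of the flux in \eqref{face} changes.

\subsection{Passing through kinks and their collisions}

\begin{proposition}\label{empty}
The set $K$ is empty.
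\end{proposition}

\begin{proof}
For $p=(t_p,x_p)$ and $0<\theta<1$, let $C_\theta(p)=\{t-t_p\le-\theta|x-x_p|\}$. Call $p\in K$ \emph{exposed} if $K\cap C_\theta(p)=\{p\}$ for some $\theta$. For any $p\in K$ and any $\theta$, the set $K\cap C_\theta(p)$ is compact, and a point where $t$ is minimal on it is exposed. Letting $\theta\to1$, we see that
\begin{equation}\label{future}
\begin{array}{c}
\text{every point of $K$ lies in the closed future light cone}\\
\text{of a limit of exposed points.}
\end{array}
\end{equation}
We first show that an exposed point $p$ must be a vertex. We use coordinates centered at $p$. Below, $\delta>0$ is small, and the constants do not depend on $\delta$.

\emph{Case 1: $p\notin\Sigma$.} Take any $k$, and take $\theta<\theta'<1$. The spacelike hypersurface $H=\{t=-\theta'\sqrt{|x|^2+\delta^2}\}$ meets every line parallel to $k$ once, transversally. Define a clock by $s=\sigma$ on $H+\sigma k$. Then $s(p)=c\delta$ with $c>0$, and we put $\Omega=\{s<2c\delta\}$. As $\theta'>\theta$, the set $\Omega\setminus C_\theta(p)$ lies within distance $C\delta$ of $p$. So does $K_0=K\cap\Omega$, which therefore misses $\Sigma$. Lemma \ref{core} applies with $\Pi=\emptyset$ and contradicts $p\in K_0$.

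Let $\Gamma$ be the initial curve. Every point of $\Sigma$ is in the future light cone of a point of $\Gamma$. By Case 1 and \eqref{future}, we have in the original coordinates
\begin{equation}\label{speed}
K\subset\{{\rm dist}(x,\Gamma)\le t\}.
\end{equation}

In the next two cases, $p\in\Sigma$ is not a vertex. Then one of $a,b$ is constant near $p$, say $b$. With $k=(1,b)$, the world sheet near $p$ consists of one or two faces, which we take as $\Pi$. It is a Lipschitz graph $y=Y(q)$, with $Y(0)=0$.

\emph{Case 2: $p$ occurs after the initial time.} Take $s$, $\Omega$ and $K_0$ as in Case 1, with this $k$. A slice meeting $K_0$ has $|s|+|q|\le C\delta$. Its disc $\{|y|<C'\delta\}$ lies within distance $C''\delta$ of $p$, because the construction is homogeneous in $\delta$. For $C'$ large, $\delta$ small and $q\ne0$, this disc satisfies ii). Lemma \ref{core} gives a contradiction.

\emph{Case 3: $p$ occurs at the initial time.} Take $s=t+\frac14\sqrt{q^2+\delta^2}$ and $\Omega=\{s<\delta\}$, which contains $p$. On $K\cap\Omega$ we have $0\le t<\delta$ and $|q|<4\delta$. Let $U$ be a small fixed ball around $p$. By \eqref{speed} and the graph property, $K_0=K\cap\Omega\cap U$ lies within distance $C\delta$ of $p$. So it is open and closed in $K\cap\Omega$. The time is constant on each slice, and positive on almost every slice meeting $K_0$. The discs $\{|y|<C'\delta\}$ satisfy ii), and we again get a contradiction.

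So all exposed points are vertices. Suppose that $K\ne\emptyset$. By \eqref{future}, $K$ is covered by the future light cones of the vertices that belong to $K$. Let $p$ be an earliest such vertex, and center the coordinates at $p$. For small $\delta$ and $\Omega=\{t<\delta\}$, the set
$$
K_0=K\cap\Omega\cap\{|x|\le t\}
$$
is open and closed in $K\cap\Omega$.

Near $p$, the four faces consist of points $u\ell+vk$, where $\ell$ depends on the sign of $u$ and $k$ on the sign of $v$. The Minkowski square of such a point is $-2uv(1-a\cdot b)$. Hence $\Sigma$ meets $\{|x|\le t<\delta\}$ only in the face $\Pi$ on which $u,v\ge0$. Take the vector $k$ of this face and the clock $s=t$. Almost every slice meeting $\Sigma\cap K_0$ cuts the light cone in a closed disc that misses $K\setminus K_0$ and meets $\Sigma$ at a single point, interior to $\Pi$. A slightly larger disc satisfies ii). Lemma \ref{core} now contradicts $p\in K_0$.
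\end{proof}

\subsection{Embedded polygonal approximation}

Replacing $a$ and $b$ by rapidly oscillating unit vectors is a standard device \cite{Br,BHNO}. Here we must do it without creating any self-intersection. In view of \eqref{self}, we say that $a$ and $b$ are \emph{$r_0$-separated} if
$$
\inf_{0<r\le r_0}{\rm dist}\big(a_r(\R),b_r(\R)\big)>0 .
$$
This property is stable under small uniform perturbations of $a$ and $b$.

\begin{lemma}\label{smooth}
If $X$ is tame, there is $r_0>0$ such that $a_h$ and $b_h$ are $r_0$-separated for every $h\in(0,r_0]$.
\end{lemma}

\begin{proof}
Set $(a_h)_0=a_h$ and $(b_h)_0=b_h$. By compactness, it suffices to find $r_0$ such that $(a_h)_r(u)\ne(b_h)_r(v)$ for all $u,v$, all $0<h\le r_0$ and all $0\le r\le r_0$. If there is none, equality holds along a sequence with $h,r\to0$, $u\to u_0$ and $v\to v_0$. Any limit of the common value lies in both $[a(u_0-),a(u_0+)]$ and $[b(v_0-),b(v_0+)]$. So $a$ and $b$ are $C^1$ and of unit length near $u_0$ and $v_0$.

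Now $(a_h)_r(u)$ is the expectation of $a(u+Z)$, where $Z$ is the sum of independent uniform variables on $[0,h]$ and $[0,r]$. Therefore
$$
1-|(a_h)_r(u)|^2={\rm Var}\;a(u+Z)=\big(|a'(u_0)|^2+o(1)\big)\frac{h^2+r^2}{12}.
$$
The same formula for $b$ gives $|a'(u_0)|=|b'(v_0)|$, contrary to tameness.
\end{proof}

\begin{lemma}\label{zigzag}
Let $a$ and $b$ be $L$-periodic and $r_0$-separated. Assume that $a$ is continuous and piecewise affine, with $|a|<1$. Assume that $b$ is either continuous and piecewise affine, or a step function. Then $a$ is a weak-$*$ limit of $L$-periodic step functions $\tilde a$ of unit length, with the same mean as $a$, such that $\tilde a$ and $b$ are $r_0$-separated.
\end{lemma}

\begin{proof}
Let $P$ be the range of $b$ together with the segments spanning its jumps. It is a finite union of segments, and it is the Hausdorff limit of $b_r(\R)$ as $r\to0$. So $P$ is disjoint from the polygon $a(\R)$.

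Choose a unit vector $e$ such that no line parallel to $e$ meets $P\cup a(\R)$ in three distinct points. Almost every $e$ will do. Indeed, the three points would lie on three lines from a fixed finite family. If two of these lines lie in a plane, $e$ is parallel to that plane. If they are pairwise skew, their transversals form a smooth one-parameter family.

Thus, for each $c\in a(\R)$, one of the half-lines $c\pm\R_+e$ misses $P$. By compactness, one of them stays at a distance from $P$ that is bounded below independently of $c$.

Divide the period into many equal cells $[u_j,u_{j+1}]$. Let $\bar a$ be equal, on the $j$th cell, to the average $c_j$ of $a$. Since $P+\R e$ is a null set, a small perturbation of the $c_j$ preserving their sum makes every line $c_j+\R e$ miss $P$. If the cells and the perturbation are small enough, then $|c_j|<1$, the functions $\bar a$ and $b$ are $r_0$-separated, and there are signs $\sigma_j$ such that the closed set
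$$
W=\bigcup_j\,(c_j+\R e)\;\cup\;\bigcup_j\big([c_{j-1},c_j]+\sigma_j\R_+e\big)
$$
misses $P$.

Cut each half cell into intervals of length $h$. The line $c_j+\R e$ meets the unit sphere in two points, one on each side of $c_j$. On each small interval of the $j$th cell, let $\tilde a$ take these two values one after the other, with mean $c_j$. Then $\tilde a=\bar a+g'e$, where $g$ vanishes at the ends of the small intervals and $|g|\le2h$. On each of them $g$ has a sign, which we can choose by ordering the two values. We arrange that $\sigma_jg\le0$ on the half cell to the left of $u_j$ and $\sigma_jg\ge0$ on the half cell to its right. We have
\begin{equation}\label{avg}
\tilde a_r(u)=\bar a_r(u)+\frac{g(u+r)-g(u)}r\,e .
\end{equation}

Let $r$ be at most half the length of a cell. If $[u,u+r]$ lies in one cell, $\tilde a_r(u)$ belongs to one of the lines in $W$. Otherwise it belongs to one of the half strips, by the choice of signs. So there is $r_1>0$, independent of $h$, such that $\tilde a_r(\R)$ and $b_r(\R)$ stay a fixed distance apart for $r\le r_1$. For $r_1\le r\le r_0$, \eqref{avg} gives $|\tilde a_r-\bar a_r|\le4h/r_1$. Hence $\tilde a$ and $b$ are $r_0$-separated for small $h$. Finally $\tilde a\rightharpoonup\bar a$ as $h\to0$, and $\bar a$ is uniformly as close to $a$ as we wish.
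\end{proof}

We can now prove the first two theorems.

\subsubsection*{Proof of Theorem \ref{poly}}
Well prepared data are constructed in Appendix 1. For any such data, Proposition \ref{empty} shows that every limit of $(T_\e,J_\e)1_{t>0}$ equals $(T_X,J_X)1_{t>0}$ on $I\times\R^3$. Negative times follow by time reversal.

\subsubsection*{Proof of Theorem \ref{main}}
Take $r_0$ from Lemma \ref{smooth}. For small $h$, the functions $(1-h)a_h$ and $(1-h)b_h$ are continuous and $r_0$-separated, have the same mean, and take values in the open unit ball. We approximate them uniformly by piecewise affine functions with the same properties. We then apply Lemma \ref{zigzag} twice, the second time with the roles of $a$ and $b$ exchanged. This gives polygonal strings $X^n$ such that $a^n\rightharpoonup a$ and $b^n\rightharpoonup b$ weak-$*$, and such that $a^n,b^n$ are $r_0$-separated, with $r_0$ independent of $n$. In particular $X^n\to X$ locally uniformly.

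Let $0\in I'\Subset I$. By separation, $X^n$ has no self-intersection \eqref{self} with $r\le r_0$. The parameters with $r_0\le r\le L/2$ and time in $\overline{I'}$ form a compact set on which $X$ has no self-intersection. So $X^n$ is embedded on $I'$ for large $n$.

Since $a^n$ and $b^n$ depend on different variables, $a^n(u)\otimes b^n(v)\rightharpoonup a(u)\otimes b(v)$ weak-$*$. By \eqref{TX}, $T_{X^n}\to T_X$ and $J_{X^n}\to J_X$. Every $X^n$ has energy $2\mu L$. We apply Theorem \ref{poly} to each $X^n$, on intervals exhausting $I$, and let $n=n(\e)$ tend to infinity slowly enough. This gives \eqref{conv}.

\section{Appendix 1: construction of well prepared data}

The data are $(\phi,A,\varpi,E)$ on $\R^3$, where $\varpi=D_0\phi$ and $E_j=F_{0j}$. They must satisfy the Gauss law $\e^2\nabla\cdot E=\langle i\phi,\varpi\rangle$, that is,
$$
\Lambda(f):=\int\langle\varpi,i\phi\rangle f+\e^2E\cdot\nabla f=0\quad\text{for all }f\in H^1(\R^3).
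$$
If moreover $(\phi-1,A,\varpi,E)\in H^m$ for all $m$, they generate a global smooth solution \cite{EM}.

Let $X$ be polygonal and embedded near $t=0$, and fix $\delta\in(0,1)$. Choose a competitor $(\Phi,\mathcal A)$ in the definition of $\mu$, for $\e=1$, with energy at most $\mu+\delta^2$.

\emph{The edges.} Each edge of the initial polygon lies in the timelike plane of a face. Let $Y:\R^{1+3}\to\R^2$ be orthonormal Minkowski coordinates normal to this plane, vanishing on it and oriented so that the vorticity below points along $b-a$. Pull back $(\Phi,\mathcal A)$ by $Y/\e$ and take the data at $t=0$. Outside a tube of radius $O(\e)$ they are gauge equivalent to the vacuum $(1,0,0,0)$.

In the rest frame of the face, the pulled back fields have $T_\e^{00}=-T_\e^{33}=e_\e$. The only other nonzero components are $T_\e^{ij}$ with $i,j\in\{1,2\}$. The integral $\int T_\e^{ij}B_{ij}\,dY$ is the derivative at $\tau=0$ of the planar energy under pullback by $1+\tau B$. This energy is at least $\mu$, and its second derivative is bounded for $|B|\le1$ and $|\tau|\le1/2$. So $\int T_\e^{ij}dY=O(\delta)$. The total vorticity of the profile is $2\pi$. Hence each edge gives its contribution to \eqref{prepared} as $\e\to0$, up to $O(\delta)$.

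\emph{The corners.} Magnify a corner by $1/\e$. We see two tubes around distinct half-lines, which are disjoint outside a fixed ball. Glue them to the vacuum by the gauge transformations above. This gives data in a Hermitian line bundle over the complement of the ball. The magnetic flux through a surrounding sphere is $2\pi-2\pi=0$, so the bundle extends over the ball. Extend the data smoothly in any fixed way. After scaling back, the corner has energy $O(\e)$.

The resulting bundle over $\R^3$ is trivial. Since the exterior of a ball is simply connected, we can choose a gauge in which $(\phi,A)=(1,0)$ outside a compact set.

\emph{The Gauss law.} Put $\|f\|^2=\int|\phi|^2f^2+\e^2|\nabla f|^2$. For fixed $\e$ this is an equivalent norm on $H^1$. We claim that
\begin{equation}\label{gauss}
|\Lambda(f)|\le(C\delta+C_\delta\sqrt\e)\|f\| .
\end{equation}
The regions of size $O(\e)$ around the corners give the second term, by the Cauchy--Schwarz inequality. On an edge, take $x_3$ along the edge and let its normal velocity be $(w,0,0)$. There $\varpi=-wD_1\phi$ and $E=(0,-wF_{12},0)$. The contribution of one cross section to $\Lambda(f)$ is
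$$
-w\int\langle D_1\phi,i\phi\rangle f+\e^2F_{12}\,\partial_2f\;dx_1dx_2 .
$$
This expression keeps its form in the rest coordinates $Y_1=x_1/\sqrt{1-w^2}$, $Y_2=x_2$. There it is $w$ times the first variation of the planar energy when $\tau f\,dY_1$ is added to the connection. It is unchanged if $f$ is cut off over a distance $\e$ outside the tube, where $|\phi|=1$.

The varied energy is a quadratic polynomial in $\tau$, bounded below by $\mu$ and at most $\mu+\delta^2$ at $\tau=0$. So the first variation is at most $C\delta(\int|\phi|^2f^2+\e^2|\nabla f|^2)^{1/2}$, with the integral taken over the cross section of the enlarged tube. Integration in $x_3$ gives \eqref{gauss}.

Let $f_\e$ represent $\Lambda$ in the scalar product of $\|\cdot\|$. By elliptic regularity, $f_\e\in H^m$ for all $m$. The data $(\phi,A,\varpi-if_\e\phi,E-\nabla f_\e)$ satisfy the Gauss law. This correction leaves $J_\e^{\alpha0}$ unchanged, and by \eqref{gauss} it changes $T_\e^{\alpha0}$ by at most $C\delta+o(1)$ in $L^1$. Letting $\delta\to0$ slowly with $\e$, we obtain well prepared data.

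\section{Appendix 2: the Ginzburg--Landau wave equation}

We prove Theorem \ref{GL}. The field equations were used only for the conservation laws with their initial values, for \eqref{DEC}, for Lemma \ref{lower} and for the data. The statements that concern $T$ alone are unchanged. For the vorticity we use the compactness theorem of Jerrard and Soner \cite{JS} and the product estimate of Sandier and Serfaty \cite[Theorem 1]{SS}, in the following form.

Suppose that $\int|\nabla\phi_\e|^2+\e^{-2}(1-|\phi_\e|^2)^2=O(|\log\e|)$ on bounded subsets of $\R^4$. Then, along a subsequence, $d\langle i\phi_\e,d\phi_\e\rangle$ converges in distributions to a measure $\bar\omega$. For continuous compactly supported vector fields $V,V'$,
\begin{equation}\label{product}
\Big|\int\bar\omega(V,V')\Big|\le\liminf_{\e\to0}\frac1{|\log\e|}\int|V\cdot\nabla\phi_\e|^2+|V'\cdot\nabla\phi_\e|^2 .
\end{equation}

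We apply this to $\phi_\e(\max(t,0),x)$. By \eqref{product}, $\bar\omega$ is dominated by the limit energy measure, which does not charge $\{t=0\}$. For $t<0$, $\bar\omega$ is the static extension of the initial vorticity. So $J_\e1_{t>0}$ converges to a measure $J$ with $|J|\le CT^{00}$, and $G$ is divergence free. Taking for $V,V'$ multiples of the two coordinate fields of the slices, \eqref{point} and \eqref{product} give $T(\xi,\zeta)\ge\pi|J(\xi,ds)|$. This implies Lemma \ref{lower}.

It remains to construct data. Let $\Phi(Y)=\varrho(|Y|)Y/|Y|$ be smooth, with $\varrho>0$ on $(0,\infty)$, $\varrho(r)=r$ for small $r$ and $\varrho=1$ for large $r$. Carry out the first two steps of Appendix 1 with this profile and with a fixed small width $\delta$ in place of $\e$. By Sard's theorem we may choose the extensions at the corners transverse to zero. Call $\psi$ and $\varpi$ the resulting scalar field and its velocity, and set
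$$
\phi_\e(0)=\Phi(\psi/\e),\qquad\partial_t\phi_\e(0)=d\Phi(\psi/\e)\,\varpi/\e .
$$
These data equal $(1,0)$ outside a compact set and generate global smooth solutions \cite{Jo}.

As $\e\to0$, the vorticity converges to the oriented curve $\{\psi=0\}$. Outside a tube of radius $O(\e)$ around this curve, $\phi_\e=\psi/|\psi|$, and the tube has bounded energy. Linearizing $\psi$ at its zeros, we see that the normalized $T_\e^{\alpha0}$ converge to measures on the curve. Their densities depend only on $(\varpi,\nabla\psi)$, up to a nonzero complex factor.

On the edges, $(\varpi,\nabla\psi)$ is such a multiple of $dY$. For the map $Y/|Y|$ in the rest frame, the integrals of $T^{00}$ and $-T^{33}$ over $\{\e<|Y|<1\}$ equal $\pi|\log\e|$, and those of the other components vanish. So the edges give the densities \eqref{prepared} with $\mu=\pi$. By scaling, the corners contribute $O(\delta)$. Letting $\delta\to0$ slowly with $\e$ completes the proof.

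\end{document}
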